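\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Dir}{\mathcal{D}}
\newcommand{\Har}{\mathcal{H}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\bet}{b_1^{(2)}}
\parskip=\medskipamount

\begin{document}
\title[Bounded cohomology and the first $\ell^2$-Betti number]
{Bounded cohomology of groups with positive first $\ell^2$-Betti number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a countable group with positive first $\ell^2$-Betti
number. We prove that the second bounded cohomology of $\Gamma$ is
infinite dimensional, both with real coefficients and with
coefficients in $\ell^p(\Gamma)$ for $p\in[1,\infty)$. No action on a
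hyperbolic space is assumed. As a consequence, if $\Gamma$ is finitely
presented then its space of homogeneous quasi-morphisms is infinite
dimensional. For $L^p$-coefficients with $p\in(1,\infty)$,
non-vanishing extends to unimodular totally disconnected groups.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{cocycle} of a group $\Gamma$ with values in a representation
space $E$ is a map $\alpha:\Gamma\to E$ with
$\alpha(gh)=\alpha(g)+g\alpha(h)$. The \emph{first $\ell^2$-Betti
number} $\bet(\Gamma)$ of a countable group is positive if and only if
$\Gamma$ is non-amenable and has an unbounded cocycle with values in
$\ell^2(\Gamma)$ (see \cite{CG86,BV97} and Corollary 2.4 of
\cite{PT11}). Groups of deficiency at least two have this property,
and so do all groups which are measure equivalent to a non-abelian
free group \cite{G02}. There are also finitely generated torsion
groups \cite{O09} and finitely generated simple groups \cite{OT13}
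with $\bet>0$.

By a \emph{coefficient module} for a locally compact group $G$ we mean
a separable real Banach space $E$ which is a dual space, together with
a continuous action of $G$ by linear isometries each of which is
weak$^*$-continuous. Every continuous isometric representation on a
separable reflexive space is an example, and so is $\ell^1(\Gamma)$
for a countable group $\Gamma$. The \emph{continuous bounded
cohomology} $H^*_{cb}(G,E)$ is the cohomology of the complex of
bounded continuous equivariant maps $G^{n+1}\to E$ with the
homogeneous coboundary operator \cite{M01}. For discrete groups we
write $H^*_b$.

The main source of classes in degree two is negative curvature.
Building on work of Monod and Shalom \cite{MS04} and of Mineyev, Monod
and Shalom \cite{MMS04}, Hamenst\"adt \cite{H09} proved that
$H^2_{cb}(G,L^p(G))\neq 0$ for $p\in(1,\infty)$ if $G$ is a closed
group of isometries of a proper hyperbolic space with infinite limit
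set and without fixed point at infinity. For acylindrically hyperbolic
groups, second bounded cohomology is infinite dimensional with real
coefficients \cite{BF02}, with coefficients in $\ell^p$
\cite{H08,HO13} and, in the absence of finite normal subgroups, with
uniformly convex coefficients \cite{BBF16}. All these results depend
on the presence of hyperbolic isometries.

Monod and Shalom \cite{MS06} proposed the condition
$H^2_b(\Gamma,\ell^2(\Gamma))\neq0$ itself as a notion of negative
curvature, and they proved orbit equivalence rigidity theorems for the
class $\mathcal{C}_{\rm reg}$ of groups which satisfy it. This
condition has much in common with the condition $\bet(\Gamma)>0$. Both
are invariant under measure equivalence, and both exclude infinite
amenable normal subgroups. Thom \cite{T09} studied the two side by
side. To our knowledge, it has remained open whether the second
implies the first. In this direction, Osin \cite{O15} showed that a
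finitely presented group with $\bet>0$ which maps onto $\mathbb{Z}$ is
acylindrically hyperbolic. We prove the implication for all countable
groups, and with arbitrary coefficient modules.

\begin{theorem}\label{main}
Let $\Gamma$ be a countable group with $\bet(\Gamma)>0$. Then the
spaces $H^2_b(\Gamma,\R)$ and $H^2_b(\Gamma,\ell^p(\Gamma))$,
$p\in[1,\infty)$, are infinite dimensional. More generally, $\Gamma$
has a largest finite normal subgroup $N$, and for every coefficient
module $E$ the following alternative holds.
\begin{enumerate}
\item $N$ fixes a nonzero vector in $E$, and $H^2_b(\Gamma,E)$ is
infinite dimensional.
\item $N$ fixes no nonzero vector in $E$, and $H^2_b(\Gamma,E)=0$.
\end{enumerate}
\end{theorem}

Thus the results of \cite{MS06} on the class $\mathcal{C}_{\rm reg}$
are available for groups with $\bet>0$. By \cite{O09}, this class
contains finitely generated torsion groups. Such groups have no
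nontrivial free subgroups, and none of their elements can act as a
hyperbolic isometry.

A \emph{quasi-morphism} is a function $q:\Gamma\to\R$ such that
$q(gh)-q(g)-q(h)$ is bounded. It is \emph{homogeneous} if
$q(g^n)=nq(g)$ for all $g\in\Gamma$ and $n\in\mathbb{Z}$. The case of
real coefficients in Theorem \ref{main} has the following algebraic
consequence.

\begin{theorem}\label{qm}
Let $\Gamma$ be a finitely presented group with $\bet(\Gamma)>0$. Then
the space of homogeneous quasi-morphisms of $\Gamma$ is infinite
dimensional. In particular, $\Gamma$ has an element of infinite order,
and commutator length is unbounded on $[\Gamma,\Gamma]$.
\end{theorem}

The torsion groups mentioned above show that finite generation is not
sufficient here. We do not decide whether every group as in Theorem
\ref{qm} is acylindrically hyperbolic.

For locally compact groups we obtain a counterpart of the
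non-vanishing theorem of \cite{H09} in which the hyperbolic space has
disappeared from the hypothesis.

\begin{theorem}\label{td}
Let $G$ be a non-amenable, unimodular, second countable, totally
disconnected locally compact group which has an unbounded continuous
cocycle with values in $L^2(G)$. Then $H^2_{cb}(G,L^p(G))\neq0$ for
every $p\in(1,\infty)$.
\end{theorem}

In the proofs, thin triangles are replaced by an inequality which
holds in every electrical network. A \emph{network} is a countable set
$V$ with a symmetric function $c:V\times V\to[0,\infty)$, vanishing on
the diagonal, such that the pairs $\{a,b\}$ with $c(a,b)>0$ are the
edges of a connected graph. Let $v_{xy}:V\to\R$ be the potential of
the unit current from $x$ to $y$, with free boundary conditions (see
Section 2). For functions $u,u'$ on $V$ put
\begin{equation}\label{area}
A(u,u';x,y,z)=\det\begin{pmatrix}1&1&1\\ u(x)&u(y)&u(z)\\
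u'(x)&u'(y)&u'(z)\end{pmatrix}.
\end{equation}
This is twice the signed area of the triangle in $\R^2$ whose vertices
are the images of $x,y,z$ under $(u,u')$.

\begin{theorem}\label{ineq}
For every network $(V,c)$ and all $x,y,z\in V$,
\[\sum_{a,b,b'\in V}c(a,b)\,c(a,b')\,
\bigl\vert A(v_{xy},v_{xz};a,b,b')\bigr\vert\leq 6.\]
\end{theorem}

If the network is a tree, then the summands vanish unless $a$ is the
center of the tripod spanned by $x,y,z$. This is the mechanism behind
the cocycle of Monod and Shalom for trees \cite{MS04}. In a general
finite network, a determinant of currents is the expected value of the
same determinant in a random spanning tree. This identity is known,
see Maurer \cite{Ma76} and Lyons \cite{L03}. Our observation is that
the two facts combine to give bounded cocycles. Random spanning
forests were used earlier by Epstein and Monod \cite{EM09} to relate
$\bet$ to uniformly bounded representations.

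Section 2 contains the proof of Theorem \ref{ineq}. In Section 3 we
apply it to an invariant network and obtain bounded cocycles which are
harmonic in each variable. In Section 4 we show that such cocycles
embed into bounded cohomology, which yields Theorem \ref{td}. Theorem
\ref{main} is proved in Section 5. Section 6 is devoted to Theorem
\ref{qm}, to an application to quasi-cocycles and to examples.

\section{Potentials and spanning trees}

Throughout this section, $(V,c)$ denotes a network. We do not require
that vertices have finite valence. All functions are real valued.
The \emph{energy form} is
\[\En(u,u')=\frac12\sum_{a,b\in V}c(a,b)\,(u(b)-u(a))\,(u'(b)-u'(a)),\]
and we write $\En(u)=\En(u,u)$. Let $\Dir$ be the space of functions
of finite energy modulo constants. If $\gamma$ is a simple edge path
from $x$ to $y$, then the Cauchy--Schwarz inequality gives
\begin{equation}\label{path}
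\vert u(y)-u(x)\vert^2\leq\En(u)\sum_{e\in\gamma}c(e)^{-1}.
\end{equation}
Hence $(\Dir,\En)$ is a Hilbert space, and there is a unique
$v_{xy}\in\Dir$ with
\begin{equation}\label{potential}
\En(v_{xy},u)=u(y)-u(x)\quad\text{for all }u\in\Dir.
\end{equation}
We call $v_{xy}$ the \emph{potential} from $x$ to $y$.

The determinant (\ref{area}) does not change if constants are added to
$u$ and $u'$, since it equals
\[(u(y)-u(x))(u'(z)-u'(x))-(u(z)-u(x))(u'(y)-u'(x)).\]
By (\ref{potential}) we have the \emph{reciprocity law}
\begin{equation}\label{recip}
A(v_{xy},v_{xz};a,b,b')=A(v_{ab},v_{ab'};x,y,z).
\end{equation}
Indeed, both sides equal
$\En(v_{xy},v_{ab})\En(v_{xz},v_{ab'})-
\En(v_{xy},v_{ab'})\En(v_{xz},v_{ab})$.

We first consider trees. For vertices $x,y,a,b$ of a tree $T$ let
$\theta^T_{xy}(a,b)$ be $1$ if the geodesic from $x$ to $y$ contains
the oriented edge $(a,b)$, let it be $-1$ if the geodesic contains
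$(b,a)$, and let it be $0$ in all other cases. Given $x,y,z$, define
\[D_T(a,b,b')=\theta^T_{xy}(a,b)\,\theta^T_{xz}(a,b')-
\theta^T_{xy}(a,b')\,\theta^T_{xz}(a,b).\]

\begin{lemma}\label{tripod}
For every tree $T$ and all vertices $x,y,z$ of $T$ we have
\[\sum_{a,b,b'}\vert D_T(a,b,b')\vert\leq6.\]
\end{lemma}
\begin{proof}
If two of the vertices $x,y,z$ coincide then $D_T=0$, so assume that
they are distinct. Suppose that $D_T(a,b,b')\neq0$. Then $b,b'$ are
distinct neighbors of $a$. Let $S,S'$ be the components of $T-\{a\}$
which contain $b,b'$. They are disjoint, and
\[\bigl(\theta^T_{xy}(a,b),\theta^T_{xz}(a,b)\bigr)=
\bigl(1_S(y)-1_S(x),\,1_S(z)-1_S(x)\bigr),\]
with the same formula for $b'$ and $S'$. The number $D_T(a,b,b')$ is
the determinant of these two vectors.

Neither vector is zero, so both $S$ and $S'$ meet $\{x,y,z\}$. If
$S\cup S'$ contained all three points then the sum of the two vectors
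would be zero. Thus each of $S,S'$ contains exactly one of the points.
The two vectors are then distinct elements of
$\{(-1,-1),(1,0),(0,1)\}$, and their determinant is $\pm1$. Moreover,
no component of $T-\{a\}$ contains two of the points $x,y,z$, which
means that $a$ is their median. So there is one choice for $a$, and
there are at most six choices for the ordered pair $(b,b')$.
\end{proof}

If $V$ is finite, we give each spanning tree $T$ of the network a
probability $p_T$ proportional to $\prod_{e\in T}c(e)$. The next lemma
is a special case of the extension of Kirchhoff's theorem to minors
(compare \cite{Ma76,L03}). We include the short proof.

\begin{lemma}\label{minors}
If $V$ is finite, then for all $x,y,z,a,b,b'\in V$,
\[c(a,b)\,c(a,b')\,A(v_{xy},v_{xz};a,b,b')=\sum_Tp_T\,D_T(a,b,b').\]
\end{lemma}
\begin{proof}
Both sides vanish unless $x,y,z$ are distinct and $\{a,b\},\{a,b'\}$
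are distinct edges. In the remaining case, orient all edges in such a
way that $e_1=(a,b)$ and $e_2=(a,b')$ are positively oriented. Let $B$
be the incidence matrix with the row of $x$ removed. Its rows are
indexed by $V-\{x\}$, its columns by the edges, and for a function $u$
with $u(x)=0$ the vector $B^tu$ lists the increments of $u$ along the
edges. Let $C$ be the diagonal matrix with entries $c(e)$, and put
$L=BCB^t$. Then $L$ is the matrix of the energy form, and
$v_{xy}=L^{-1}\delta_y$. Therefore the matrix $J=CB^tL^{-1}$ satisfies
\[(J\delta_y)(e_1)=c(a,b)\,(v_{xy}(b)-v_{xy}(a)),\]
and likewise with $z$ in place of $y$ or $e_2$ in place of $e_1$.

For a set $T$ of $\vert V\vert-1$ edges, a subscript $T$ denotes the
square submatrix formed by the columns in $T$. The determinant of
$B_T$ is $\pm1$ if $T$ is a spanning tree, and it is zero otherwise.
For a spanning tree let $J_T$ be the matrix $B_T^{-1}$, extended by
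zero rows for the edges outside $T$. Then
$J_T\delta_y=\theta^T_{xy}$ and $J_T\delta_z=\theta^T_{xz}$.

Let $M$ be any matrix of the same size as $B$. By the Cauchy--Binet
formula,
\begin{align*}
\det(I+MJ)\det L&=\det\bigl((B+M)CB^t\bigr)\\
&=\sum_T\det(B_T+M_T)\det(B_T)\prod_{e\in T}c(e)\\
&=\sum_T\det(I+MJ_T)\prod_{e\in T}c(e),
\end{align*}
where the sums run over the spanning trees. The case $M=0$ shows that
$\det L$ is the total weight of these trees. Thus
\begin{equation}\label{cb}
\det(I+MJ)=\sum_Tp_T\det(I+MJ_T).
\end{equation}
Now take $M=\lambda(\delta_y\delta_{e_1}^t+\delta_z\delta_{e_2}^t)$
with $\lambda\in\R$. Using $\det(I+XY)=\det(I+YX)$ we get
\[\det(I+MJ)=\det\left(I+\lambda\begin{pmatrix}
(J\delta_y)(e_1)&(J\delta_z)(e_1)\\
(J\delta_y)(e_2)&(J\delta_z)(e_2)\end{pmatrix}\right),\]
and the same holds for each $J_T$. The lemma follows by comparing the
coefficients of $\lambda^2$ in (\ref{cb}).
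\end{proof}

\begin{proof}[Proof of Theorem \ref{ineq}]
For finite networks the theorem is immediate from Lemma \ref{tripod}
and Lemma \ref{minors}. In general, exhaust $V$ by an increasing
sequence of finite connected subsets $V_n$ which contain $x,y,z$. Let
$\En_n$ be the energy form of the network obtained by restricting $c$
to $V_n$. Let $v^n_{xy}$ be the potential in this network, normalized
to vanish at $x$.

Fix a simple path $\gamma$ from $x$ to $y$ in $V_1$ and put
$R=\sum_{e\in\gamma}c(e)^{-1}$. By (\ref{path}) and
(\ref{potential}),
\[\En_n(v^n_{xy})=v^n_{xy}(y)\leq\bigl(R\,\En_n(v^n_{xy})\bigr)^{1/2},\]
so $\En_n(v^n_{xy})\leq R$. By (\ref{path}) again, the values of
$v^n_{xy}$ at any given vertex are bounded. After passing to a
subsequence, these functions converge pointwise to a function $w$.

Consider the increments of $v^n_{xy}$ along the edges of $V_n$,
extended by zero to all other edges. They form a bounded sequence in
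the $\ell^2$-space of the edge set with weights $c$. This sequence
converges pointwise, and hence weakly, to the increments of $w$. It
follows that $w$ has finite energy and that for all $u\in\Dir$,
\[\En(w,u)=\lim_{n\to\infty}\En_n(v^n_{xy},u\vert_{V_n})=u(y)-u(x).\]
Thus $w=v_{xy}$. In the same way, a further subsequence of $v^n_{xz}$
converges pointwise to $v_{xz}$. The inequality for $V$ now follows
from the inequalities for the $V_n$ and Fatou's lemma.
\end{proof}

{\bf Remark:} If the network is a tree with unit conductances and if
none of $x,y,z$ lies between the other two, then equality holds in
Theorem \ref{ineq}.

\section{Harmonic bounded cocycles}

In this section and the next, $G$ is a group which satisfies the
assumptions of Theorem \ref{td}. In particular, $G$ may be any
countable group with $\bet(G)>0$.

For a compact open subgroup $U<G$ we consider the countably infinite
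set $V=G/U$ with base point $o=U$, and we normalize the Haar measure
$m$ by $m(U)=1$. Then $\ell^2(V)$ is the space of right $U$-invariant
functions in $L^2(G)$. Call a network $(V,c)$ \emph{admissible} if $c$
is $G$-invariant, if $c(x,y)>0$ whenever $x\neq y$, and if
$\sum_yc(x,y)=1$ for all $x$. Such a network defines a random walk on
$V$ with transition operator
\[Pu(x)=\sum_yc(x,y)u(y).\]
A function $u$ is \emph{harmonic} if $Pu=u$. Let $\Har\subset\Dir$ be
the space of harmonic functions of finite energy modulo constants. The
following lemma is a version of the standard relation between cocycles
and harmonic functions (compare \cite{BV97}).

\begin{lemma}\label{network}
There are a compact open subgroup $U<G$, trivial if $G$ is discrete,
and an admissible network on $V=G/U$ with the following properties.
\begin{enumerate}
\item The norm of $P$ on $\ell^2(V)$ is smaller than one.
\item $\Dir$ is the orthogonal direct sum of $\ell^2(V)$ and $\Har$.
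\item $\dim\Har\geq2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $G$ is not amenable, there are a compact set $Q\subset G$ and a
number $\kappa>0$ such that
\begin{equation}\label{gap}
\max_{s\in Q}\Vert s\xi-\xi\Vert\geq\kappa\Vert\xi\Vert
\quad\text{for all }\xi\in L^2(G).
\end{equation}
This holds for the left and for the right regular representation, as
they are equivalent. Recall that a cocycle with values in a Hilbert
space is bounded if and only if it is a coboundary. We proceed in
three steps.

{\sl Step 1:} The subgroup $U$.

Let $\alpha:G\to L^2(G)$ be an unbounded continuous cocycle for the
left regular representation. Choose a decreasing basis $U_n$ of
neighborhoods of the identity which consists of compact open
subgroups, with $U_n$ trivial if $G$ is discrete. The orthogonal
projections $\pi_n$ onto the right $U_n$-invariant functions are
equivariant, and they converge strongly to the identity. Suppose that
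for each $n$ there is $\xi_n$ with $\pi_n\alpha(g)=g\xi_n-\xi_n$ for
all $g$. By (\ref{gap}) the sequence $\xi_n$ is bounded, and a weak
cluster point $\xi$ satisfies $\alpha(g)=g\xi-\xi$. This is a
contradiction.

Thus we may assume that $\alpha$ takes values in $\ell^2(V)$, where
$V=G/U$ for some $U=U_n$. As $U$ is compact, after subtracting a
coboundary we may also assume that $\alpha$ vanishes on $U$. Then
$\alpha(g)$ depends only on $go$, and $u(go)=\alpha(g)(o)$ defines a
function $u$ on $V$. We have $u(gso)-u(go)=\alpha(s)(g^{-1}o)$. Since
$G$ is unimodular, this implies
\begin{equation}\label{displace}
\int_G\vert u(gso)-u(go)\vert^2\,dm(g)=\Vert\alpha(s)\Vert^2.
\end{equation}
The right hand side is unbounded in $s$. Hence $u$ is not the sum of a
constant and a function in $\ell^2(V)$.

{\sl Step 2:} The network.

The sets $Uso\cup Us^{-1}o$ with $s\notin U$ are finite, and they
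partition $V-\{o\}$. A symmetric $G$-invariant function $c$ which
vanishes on the diagonal is obtained by prescribing a constant value
for $c(o,\cdot)$ on each of these sets. Choose these values positive
and so small that
\[\sum_{so\in V}c(o,so)\bigl(1+\Vert\alpha(s)\Vert^2\bigr)<\infty.\]
After multiplication by a constant, $c$ is admissible. For every
function $f$ on $V$ we have
\begin{equation}\label{energy}
\En(f)=\frac12\sum_{so\in V}c(o,so)\int_G\vert f(gso)-f(go)\vert^2\,dm(g).
\end{equation}
In particular, $u$ has finite energy by (\ref{displace}).

{\sl Step 3:} Verification of the three properties.

The set $Qo$ is finite. Thus (\ref{gap}) and (\ref{energy}) give a
number $\kappa'>0$ with
\[\kappa'\Vert f\Vert^2\leq\En(f)=\Vert f\Vert^2-\langle Pf,f\rangle
\leq2\Vert f\Vert^2\quad\text{for all }f\in\ell^2(V).\]
The operator $P$ is self-adjoint, and
$\vert\langle Pf,f\rangle\vert\leq\langle P\vert f\vert,\vert
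f\vert\rangle\leq(1-\kappa')\Vert f\Vert^2$. This shows (1).

The same estimate shows that $\ell^2(V)$ embeds as a closed subspace
of $\Dir$ in which the finitely supported functions are dense. Since
$\En(w,\delta_x)=w(x)-Pw(x)$, its orthogonal complement is $\Har$.
This is (2).

By Step 1, the component of $u$ in $\Har$ is nonzero. If $\Har$ were
spanned by a single element $w$, then $G$ would act on $\Har$ by
signs. So $\vert w(y)-w(x)\vert$ would be constant on each $G$-orbit
of pairs $x\neq y$. These orbits are infinite and $c$ is a positive
constant on each of them. Finiteness of the energy would then force
$w$ to be constant. This proves (3).
\end{proof}

We fix a network as in Lemma \ref{network}. The group $G$ acts on
$\Har$ by orthogonal transformations. Let $h_{xy}$ be the component of
$v_{xy}$ in $\Har$. Then $gh_{xy}=h_{gx,gy}$ and
$h_{xy}=h_{oy}-h_{ox}$. Moreover,
\begin{equation}\label{reproduce}
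\En(w,h_{xy})=w(y)-w(x)\quad\text{for }w\in\Har,
\end{equation}
so the vectors $h_{oy}$ span a dense subspace of $\Har$. Define
\begin{align}\label{kernel}
\Phi(x,y,z;a,b,b')&=A(h_{ab},h_{ab'};x,y,z)\\
&=\En(h_{xy},h_{ab})\En(h_{xz},h_{ab'})-
\En(h_{xy},h_{ab'})\En(h_{xz},h_{ab}).\notag
\end{align}
The function $\Phi$ is invariant under the diagonal action of $G$.

We say that a map $\omega$ from $V^3$ to a Banach space is a
\emph{harmonic two-cocycle} if it is alternating, harmonic in each of
its three variables, and satisfies
\[\omega(y,z,w)-\omega(x,z,w)+\omega(x,y,w)-\omega(x,y,z)=0.\]

\begin{proposition}\label{harmonic}
For fixed $a,b,b'$, the function $\Phi(\,\cdot\,;a,b,b')$ is a
harmonic two-cocycle. For all $x,y,z\in V$ we have
\begin{equation}\label{bound}
\sum_{a,b,b'}c(a,b)\,c(a,b')\,\vert\Phi(x,y,z;a,b,b')\vert\leq6.
\end{equation}
\end{proposition}
\begin{proof}
The determinant (\ref{area}) is alternating in $x,y,z$, and it is the
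coboundary of $(x,y)\mapsto u(x)u'(y)-u(y)u'(x)$. It is linear in each
column, so it is harmonic in each variable if $u$ and $u'$ are
harmonic. This proves the first statement.

Let $X_n,Y_n,Z_n$ be independent random walks on $V$ which start at
$x,y,z$. If $u$ has finite energy, then
$\sum_bc(a,b)\vert u(b)-u(a)\vert\leq\En(u)^{1/2}$ for every vertex
$a$. Hence $u(X_n)$ is integrable, with expectation $P^nu(x)$. By
independence, for $u,u'$ of finite energy,
\[\Ex\,A(u,u';X_n,Y_n,Z_n)=A(P^nu,P^nu';x,y,z).\]
The operator $P^n$ fixes harmonic functions, and it tends to zero on
$\ell^2(V)$ by Lemma \ref{network}. Together with (\ref{recip}) we
conclude that
\begin{align*}
\Phi(x,y,z;a,b,b')&=\lim_{n\to\infty}\Ex\,A(v_{ab},v_{ab'};X_n,Y_n,Z_n)\\
&=\lim_{n\to\infty}\Ex\,A(v_{X_nY_n},v_{X_nZ_n};a,b,b').
\end{align*}
Theorem \ref{ineq} applies to every value of $(X_n,Y_n,Z_n)$. Taking
expectations and using Fatou's lemma yields (\ref{bound}).
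\end{proof}

\section{Bounded cohomology}

We keep the group $G$ and the network $(V,c)$ of Section 3. A bounded
equivariant harmonic two-cocycle $V^3\to E$ lifts to a locally
constant cocycle on $G^3$, and so it defines a class in
$H^2_{cb}(G,E)$. The next proposition shows that nothing is lost in
this process. In substance it is due to Burger and Monod \cite{BM02}
and to Kaimanovich \cite{K03}, who express it by means of the double
ergodicity of the Poisson boundary. We give a direct proof. It uses
the fact that a uniformly bounded martingale with values in a
separable dual Banach space converges in $L^1$ (Chapters III and V of
\cite{DU77}).

\begin{proposition}\label{inject}
Let $E$ be a coefficient module for $G$, and let $\omega:V^3\to E$ be
a bounded equivariant harmonic two-cocycle. If the class of $\omega$
in $H^2_{cb}(G,E)$ vanishes then $\omega=0$.
\end{proposition}
\begin{proof}
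Suppose that $\omega$ has a bounded continuous equivariant primitive
on $G^2$. By averaging this primitive over the right action of
$U\times U$ and taking the alternating part, we obtain a bounded
equivariant alternating map $\varphi:V^2\to E$ with
\[\omega(x,y,z)=\varphi(y,z)-\varphi(x,z)+\varphi(x,y).\]

{\sl Step 1:} The primitive can be chosen harmonic.

Let $P$ act on the first variable of $\varphi$. Since $\omega$ is
harmonic in $x$, so is $\varphi(x,y)-\varphi(x,z)$. Therefore
\[\eta_n(x)=\frac1n\sum_{k=0}^{n-1}P^k\varphi(x,y)-\varphi(x,y)\]
does not depend on $y$. The maps $\eta_n:V\to E$ are equivariant and
uniformly bounded. The predual of $E$ is separable, so a subsequence
converges pointwise in the weak$^*$-topology to a bounded equivariant
map $\eta$. We have
\[(P-I)\bigl(\varphi(\cdot,y)+\eta_n\bigr)=
\frac1n(P^n-I)\varphi(\cdot,y),\]
and this tends to zero uniformly. By dominated convergence,
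$\varphi(\cdot,y)+\eta$ is harmonic. Put
\[\psi(x,y)=\varphi(x,y)+\eta(x)-\eta(y).\]
Then $\psi$ is again a bounded equivariant alternating primitive of
$\omega$. It is harmonic in the first variable, and hence in both.

{\sl Step 2:} A harmonic primitive vanishes.

Let $\mu$ be the probability measure on $G$ with density $c(o,so)$
with respect to $m$. It is invariant under inversion because $c$ is
symmetric and $G$ is unimodular. If $s$ has law $\mu$ and $g\in G$,
then $gso$ has law $c(go,\cdot)$. On the probability space
$(G^{\mathbb{Z}},\mu^{\mathbb{Z}})$ with coordinates $s_i$, define for
$k,n\geq0$
\[X_k=s_0^{-1}s_{-1}^{-1}\cdots s_{-k+1}^{-1}o,\qquad
Y_n=s_1s_2\cdots s_no,\qquad M_{k,n}=\psi(X_k,Y_n).\]
Here $X_0=Y_0=o$, and $(X_k),(Y_n)$ are independent random walks on
$V$. Let $\mathcal{F}_{k,n}$ be the $\sigma$-algebra generated by the
$s_i$ with $-k<i\leq n$. Since $\psi$ is harmonic in each variable,
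\[\Ex(M_{k',n'}\mid\mathcal{F}_{k,n})=M_{k,n}\quad\text{for }
k'\geq k,\ n'\geq n.\]
The bounded martingale $M_{n,n}$ converges in $L^1$ to a random
variable $F$ with values in $E$, and
$M_{k,n}=\Ex(F\mid\mathcal{F}_{k,n})$. Put
$\epsilon_{k,n}=\Ex\Vert F-M_{k,n}\Vert$. Conditional expectations are
contractions, so $\epsilon_{k,n}\leq2\epsilon_{j,j}$ for
$j=\min\{k,n\}$. Hence $\epsilon_{k,n}\to0$ when both indices tend to
infinity.

Let $\sigma$ be the shift, $(\sigma s)_i=s_{i+1}$. By equivariance of
$\psi$,
\[M_{k,n}\circ\sigma=s_1^{-1}M_{k-1,n+1}\qquad(k\geq1).\]
In the limit we get $F\circ\sigma=s_1^{-1}F$. As $\sigma$ preserves
the measure and $G$ acts by isometries, it follows that
$\epsilon_{k,n}=\epsilon_{k-1,n+1}$. Consequently
\[\epsilon_{0,2n}=\epsilon_{2n,0}=\epsilon_{n,n}\to0.\]
Thus $F$ is almost surely equal to a function of $(s_i)_{i>0}$, and
also to a function of $(s_i)_{i\leq0}$. These two families are
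independent, so $F$ is constant. Its value is $\Ex F=\psi(o,o)=0$.

We conclude that $\psi(o,Y_1)=\Ex(F\mid\mathcal{F}_{0,1})=0$ almost
surely. Since $Y_1$ takes every value in $V-\{o\}$ with positive
probability and $\psi$ is equivariant, $\psi$ vanishes identically.
Hence so does $\omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{td}]
By (3) of Lemma \ref{network} there are $b,b'\in V$ such that
$h_{ob},h_{ob'}$ are linearly independent. For $x,y,z\in V$ define a
locally constant function on $G$ by
\[\omega(x,y,z)(g)=\Phi(x,y,z;go,gb,gb').\]
Put $R=6/(c(o,b)c(o,b'))$. By (\ref{bound}), the sum of
$\vert\Phi(x,y,z;\cdot)\vert$ over the $G$-orbit of $(o,b,b')$ is at
most $R$. The stabilizer of this triple is contained in $U$ and has
measure at most one. Therefore the norms of $\omega(x,y,z)$ in
$L^1(G)$ and in $L^\infty(G)$, and hence in $L^p(G)$, do not exceed
$R$.

By Proposition \ref{harmonic}, $\omega$ is a bounded equivariant
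harmonic two-cocycle with values in the coefficient module $L^p(G)$.
The value of $\omega(o,b,b')$ at the identity is the Gram determinant
of $h_{ob},h_{ob'}$, which is positive. By Proposition \ref{inject},
the class of $\omega$ is nonzero.
\end{proof}

\section{Countable groups}

To prove Theorem \ref{main} we integrate the cocycles of Section 3
against an orbit in the coefficient module. This causes cancellation,
most visibly for real coefficients. We control the cancellation by
choosing group elements in general position.

A group is called \emph{icc} if it is nontrivial and all its
nontrivial conjugacy classes are infinite. We start with a standard
reduction to this case.

\begin{lemma}\label{icc}
Let $\Gamma$ be a countable group with $\bet(\Gamma)>0$. Then $\Gamma$
has a largest finite normal subgroup $N$. The quotient $\Gamma/N$ is
icc, and $\bet(\Gamma/N)>0$.
\end{lemma}
\begin{proof}
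Let $N$ be the normal subgroup of all elements with finite conjugacy
class. It contains every finite normal subgroup. Each finitely
generated subgroup of $N$ has center of finite index, so $N$ is
amenable. A group with an infinite amenable normal subgroup has
vanishing $\ell^2$-Betti numbers \cite{CG86}, and hence $N$ is finite.
If the conjugacy class of $gN$ in $\Gamma/N$ is finite, then so is the
class of $g$. Thus $\Gamma/N$ is icc, and it is clearly non-amenable.

An unbounded cocycle $\alpha:\Gamma\to\ell^2(\Gamma)$ can be changed
by a coboundary so that it vanishes on $N$. Then it factors through
$\Gamma/N$ and takes values in the space of $N$-invariant vectors.
This space is the regular representation of $\Gamma/N$, so
$\bet(\Gamma/N)>0$.
\end{proof}

\begin{lemma}\label{generic}
Let $\Gamma$ be an icc group and let $F\subset\Gamma$ be a finite set
containing $1$. Then there are infinitely many $k\in\Gamma$ with
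\begin{equation}\label{position}
F\cap kFk^{-1}=\{1\}\quad\text{and}\quad F\cap kFk=\emptyset.
\end{equation}
\end{lemma}
\begin{proof}
Call a subset of $\Gamma$ \emph{small} if it is covered by finitely
many cosets of subgroups of infinite index. Finite sets are small, and
so are translates and finite unions of small sets. By a lemma of
B.~H.~Neumann \cite{N54}, $\Gamma$ is not small. Since $\Gamma$ is
icc, the set $\{y\mid ygy^{-1}=g'\}$ is small for all $g\neq1$ and all
$g'$. In particular, the elements which violate the first condition in
(\ref{position}) form a small set.

Suppose that the lemma is false. Then there is a small set $Z$ such
that every $k\notin Z$ satisfies $kfk=f'$ for some $f,f'\in F$. Fix
distinct elements $x_1,\dots,x_r$ with $r>\vert F\vert^2$, and let $y$
lie outside the small set $\bigcup_ix_i^{-1}Z$. Then there are
$i\neq j$ such that $x_iy$ and $x_jy$ satisfy the equation with the
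same pair $(f,f')$. This means that
\[yfx_iy=x_i^{-1}f',\qquad yfx_jy=x_j^{-1}f'.\]
Multiplying the first equation by the inverse of the second gives
\[y\,(fx_ix_j^{-1}f^{-1})\,y^{-1}=x_i^{-1}x_j.\]
For each of the finitely many choices of $i,j,f$, the solutions $y$ of
this equation form a small set. Hence $\Gamma$ is small, which is a
contradiction.
\end{proof}

\begin{proposition}\label{infinite}
Let $\Gamma$ be a countable icc group with $\bet(\Gamma)>0$, and let
$E\neq0$ be a coefficient module. Then $H^2_b(\Gamma,E)$ is infinite
dimensional.
\end{proposition}
\begin{proof}
We use the network of Lemma \ref{network}, with $V=\Gamma$ and $o=1$.
Fix a unit vector $\xi\in E$.

{\sl Step 1:} A family of cocycles.

Let $W\subset\Har$ be the linear span of the vectors $h_{1,s}$,
$s\in\Gamma$. It is a nonzero $\Gamma$-invariant subspace which
contains all $h_{xy}$. For $w\in\Har$ and $s\neq1$, equation
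(\ref{reproduce}) shows that
\[\sum_{g\in\Gamma}\En(w,gh_{1,s})^2=
\sum_{g\in\Gamma}\vert w(gs)-w(g)\vert^2\leq\frac{2\,\En(w)}{c(1,s)}.\]
So for $v,w\in W$ the function $g\mapsto\En(w,gv)$ is square summable.
For $v,v'\in W$ we can therefore define a bilinear map
$\Omega_{v,v'}:W\times W\to E$ by the absolutely convergent series
\[\Omega_{v,v'}(w,w')=\sum_{g\in\Gamma}
\bigl(\En(w,gv)\En(w',gv')-\En(w,gv')\En(w',gv)\bigr)\,g\xi.\]
Put $\omega_{v,v'}(x,y,z)=\Omega_{v,v'}(h_{xy},h_{xz})$. If
$v=h_{1,s}$ and $v'=h_{1,t}$ with $s,t\neq1$, then by (\ref{kernel}),
\[\omega_{v,v'}(x,y,z)=\sum_{g\in\Gamma}\Phi(x,y,z;g,gs,gt)\,g\xi.\]
By (\ref{bound}), the absolute values of the coefficients in this
series sum to at most $6/(c(1,s)c(1,t))$, independently of $x,y,z$. In
particular, $P$ may be applied term by term in each variable. Thus by
Proposition \ref{harmonic}, $\omega_{v,v'}$ is a bounded equivariant
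harmonic two-cocycle. By bilinearity in $(v,v')$, the same holds for
all $v,v'\in W$.

If a linear combination of these cocycles is trivial in
$H^2_b(\Gamma,E)$, then it vanishes identically by Proposition
\ref{inject}. The corresponding combination of the maps
$\Omega_{v,v'}$ then vanishes on all pairs $(h_{1,y},h_{1,z})$, and
hence on $W\times W$. So it suffices to find, for every $n\geq1$, a
linearly independent family of $n$ such maps.

{\sl Step 2:} Linear independence.

Fix $v\in W$ with $\En(v)=1$ and put $\tau(g)=\En(v,gv)$. Then
$\tau\in\ell^2(\Gamma)$ and $\tau(1)=1$. For $k,l\in\Gamma$ we have
\begin{equation}\label{matrix}
\Omega_{v,kv}(v,lv)=\sum_{g\in\Gamma}
\bigl(\tau(g)\tau(l^{-1}gk)-\tau(gk)\tau(l^{-1}g)\bigr)\,g\xi.
\end{equation}
Choose a finite symmetric set $F\ni1$ such that the truncation
$\tau_F=\tau1_F$ satisfies
\[4\Vert\tau\Vert_2\Vert\tau-\tau_F\Vert_2\leq\frac1{2n}.\]
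By the Cauchy--Schwarz inequality, replacing $\tau$ by $\tau_F$
changes the right hand side of (\ref{matrix}) by a vector of norm at
most $1/(2n)$, whatever $k$ and $l$ are.

By Lemma \ref{generic} we can choose inductively elements
$k_1,\dots,k_n$ which satisfy (\ref{position}) and such that
\[k_i\notin Fk_jF\cup Fk_j^{-1}F\quad\text{for }j<i.\]
Since $F$ is symmetric, this then holds for all $i\neq j$. Moreover,
the second condition in (\ref{position}) says that
$k_i\notin Fk_i^{-1}F$.

Consider the truncated sum for $k=k_j$ and $l=k_i$. If
$\tau_F(gk_j)\tau_F(k_i^{-1}g)\neq0$ then $k_i\in Fk_j^{-1}F$, and
this never happens. If $\tau_F(g)\tau_F(k_i^{-1}gk_j)\neq0$ then
$k_i\in Fk_jF$. This forces $i=j$, and then
$g\in F\cap k_iFk_i^{-1}=\{1\}$. The truncated sum is therefore equal
to $\delta_{ij}\xi$, and
\[\Vert\Omega_{v,k_jv}(v,k_iv)-\delta_{ij}\xi\Vert\leq\frac1{2n}
\qquad(1\leq i,j\leq n).\]
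Suppose that $\sum_j\lambda_j\Omega_{v,k_jv}=0$, and choose $i$ with
$\vert\lambda_i\vert$ maximal. Evaluation at $(v,k_iv)$ gives
$\vert\lambda_i\vert\leq\frac1{2n}\sum_j\vert\lambda_j\vert\leq
\frac12\vert\lambda_i\vert$. Thus all $\lambda_j$ are zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $N$ be as in Lemma \ref{icc}. The space $E^N$ of $N$-invariant
vectors is weak$^*$-closed, so it is a coefficient module for
$\Gamma/N$. Since $N$ is finite, inflation is an isomorphism
$H^2_b(\Gamma/N,E^N)\to H^2_b(\Gamma,E)$ (Corollary 8.5.2 of
\cite{M01}). If $E^N=0$ then this space is trivial. Otherwise it is
infinite dimensional by Proposition \ref{infinite}. The modules $\R$
and $\ell^p(\Gamma)$, $p\in[1,\infty)$, are coefficient modules with
nonzero $N$-invariant vectors.
\end{proof}

\section{Quasi-morphisms and quasi-cocycles}

We now compare bounded with ordinary cohomology. A finitely presented
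group has finite dimensional second real cohomology, so Theorem
\ref{qm} is contained in the following statement.

\begin{corollary}\label{quasi}
Let $\Gamma$ be a countable group such that $\bet(\Gamma)>0$ and
$H^2(\Gamma,\R)$ is finite dimensional. Then the space of homogeneous
quasi-morphisms of $\Gamma$ modulo homomorphisms is infinite
dimensional. The group $\Gamma$ has an element of infinite order, and
commutator length is unbounded on $[\Gamma,\Gamma]$.
\end{corollary}
\begin{proof}
The space in question is isomorphic to the kernel of the natural map
$H^2_b(\Gamma,\R)\to H^2(\Gamma,\R)$ (Chapter 2 of \cite{C09}). By
Theorem \ref{main}, this kernel is infinite dimensional.

Let $q$ be a homogeneous quasi-morphism which is not a homomorphism,
and let $D=\sup_{g,h}\vert q(gh)-q(g)-q(h)\vert>0$. By a lemma of
Bavard, the supremum of $\vert q\vert$ over all commutators equals $D$
(see again Chapter 2 of \cite{C09}). So there is a commutator $g$ with
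$q(g)\neq0$, and $g$ has infinite order. On a product of $r$
commutators, $\vert q\vert$ is at most $2rD$. Hence the commutator
length of $g^n$ tends to infinity with $n$.
\end{proof}

In particular, every countable torsion group with $\bet>0$ has
infinite dimensional $H^2(\Gamma,\R)$.

A \emph{quasi-cocycle} with values in $\ell^2(\Gamma)$ is a map
$q:\Gamma\to\ell^2(\Gamma)$ such that $q(gh)-q(g)-gq(h)$ is bounded.
Unbounded quasi-cocycles were used in \cite{T09} to treat hyperbolic
groups and groups with $\bet>0$ simultaneously. It turns out that they
do not lead out of the class of Monod and Shalom.

\begin{corollary}
If a non-amenable countable group $\Gamma$ has an unbounded
quasi-cocycle with values in $\ell^2(\Gamma)$, then
$H^2_b(\Gamma,\ell^2(\Gamma))\neq0$.
\end{corollary}
\begin{proof}
The coboundary of the quasi-cocycle $q$ defines a class in
$H^2_b(\Gamma,\ell^2(\Gamma))$. If this class is nonzero, we are done.
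Otherwise $q$ is at bounded distance from a cocycle. This cocycle is
unbounded, and Theorem \ref{td} applies.
\end{proof}

{\bf Examples:}

1) Theorem \ref{td} does not hold with real coefficients. Let $G$ be
the automorphism group of a regular tree $T$ of finite valence at
least three, and let $o$ be a vertex. The map
$g\mapsto\theta^T_{o,go}$ is an unbounded continuous cocycle with
values in the $\ell^2$-space of oriented edges, which is a
subrepresentation of $L^2(G)$. So $G$ satisfies the assumptions of the
theorem, but $H^2_{cb}(G,\R)=0$ (see \cite{H09}).

2) In Theorem \ref{main}, the first $\ell^2$-Betti number cannot be
replaced by the second. An irreducible cocompact lattice in
${\rm SL}(2,\R)\times{\rm SL}(2,\R)$ is measure equivalent to a
product of two surface groups, so its second $\ell^2$-Betti number is
positive \cite{G02}. Its real second bounded cohomology is finite
dimensional \cite{BM02}.

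3) The separability of the coefficient module cannot be omitted in
Theorem \ref{main}, since $H^2_b(\Gamma,\ell^\infty(\Gamma))=0$ for
every group $\Gamma$ \cite{M01}.

\end{document}
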